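# Positive Lyapunov exponent implies Anderson localization at every Diophantine frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider one-frequency Schrödinger operators with an arbitrary real-analytic potential and an arbitrary fixed Diophantine frequency. We prove Anderson localization for almost every phase throughout the set where the Lyapunov exponent is positive. There is no assumption on the coupling, the acceleration or the symmetries of the potential, and no Diophantine frequency is excluded. We also prove dynamical localization in expectation, show that the eigenfunction correlator almost surely decays at exactly the minimal Lyapunov rate, and show that the density of states is absolutely continuous.

## 1. Introduction

Let $v$ be real analytic on $\mathbb T=\mathbb R/\mathbb Z$. Let $\alpha$ be Diophantine, meaning that $\|k\alpha\|\ge c|k|^{-\tau}$ for some $c,\tau>0$ and all $k\ne0$. On $\ell^2(\mathbb Z)$ consider
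$$(H_\theta\psi)(x)=\psi(x+1)+\psi(x-1)+v(\theta+x\alpha)\psi(x).$$
Let $L(E)$ be the Lyapunov exponent and $\nu$ the density of states measure. The set $\mathcal O=\{E\in\mathbb R:L(E)>0\}$ is open [BJ2]. For a sequence $\psi$ we write $U(x)=(\psi(x),\psi(x-1))$.

Physicists read $L>0$ as localization with localization length $1/L$. Jitomirskaya, Krüger and Liu [JKL] justified this for the almost Mathieu operator: for every Diophantine $\alpha$, its averaged eigenfunction correlator decays at exactly the rate $L$. They asked for a link with the Lyapunov exponent in other models. For general $v$, even the first step has been open: does $L>0$ imply point spectrum for almost every phase at a given Diophantine frequency? See [J2, CSZ].

**Previous results.**

- For general $v$, Bourgain and Goldstein [BG] proved localization in $\mathcal O$ after removing an unspecified null set of frequencies. See [BJ1] for dynamical localization.
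- For every Diophantine $\alpha$, localization in $\mathcal O$ was known for the almost Mathieu operator [J1] and for operators of acceleration one [HS, GJ].
- For every Diophantine $\alpha$ and coupling larger than a constant depending on $\alpha$, cosine-like potentials were treated in [Si, FSW], and Eliasson [El] proved point spectrum for general $v$. In 2026, Cao–Shi–Zhang [CSZ] and Li–Wang–You–Zhou [LWYZ] proved Anderson localization in this perturbative regime.
- Absolute continuity of $\nu$ on $\mathcal O$ was known for almost every $\alpha$ [GS2], for the almost Mathieu operator [AD], for acceleration one [GJ], and at large coupling [LWYZ].

**New results.** The following hold for every real-analytic $v$ and every Diophantine $\alpha$.

**Theorem 1.** *For almost every $\theta$, the spectrum of $H_\theta$ in $\mathcal O$ is pure point, and every eigenfunction with eigenvalue $E\in\mathcal O$ satisfies*
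$$\lim_{|m|\to\infty}|m|^{-1}\log\|U(m)\|=-L(E).$$

In particular, by [SS], a nonconstant potential $\lambda v$ gives localization for all Diophantine $\alpha$ once $\lambda>\lambda_0(v)$, with $\lambda_0$ independent of $\alpha$.

Let $I$ be a bounded open interval that meets the spectrum, with $\bar I\subset\mathcal O$. Let $L_I$ be the infimum of $L$ over the spectrum in $I$. Define the eigenfunction correlator
$$\mathcal Q_\theta(m)=\sum_{E_s\in I}\|U_s(0)\|\,\|U_s(m)\|,$$
where the sum is over normalized eigenfunctions.

**Theorem 2.** *There is $c>0$ such that, for large $|m|$,*
$$\big|\{\theta:\mathcal Q_\theta(m)>e^{-L_I|m|+|m|^{1-c}}\}\big|\le e^{-|m|^c}.$$
*Moreover, $-|m|^{-1}\log\mathcal Q_\theta(m)\to L_I$ for almost every $\theta$, and*
$$\int_{\mathbb T}\sup_t|\langle\delta_m,e^{-itH_\theta}1_I(H_\theta)\delta_0\rangle|\,d\theta\le Ce^{-|m|^c}.$$

**Theorem 3.** *For each compact interval $I\subset\mathcal O$ there are $c,C>0$ with $\nu(S)\le C|S|^c$ for all Borel sets $S\subset I$. In particular, $\nu$ is absolutely continuous on $\mathcal O$.*

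The exact rate in Theorem 2 is an almost sure rate. For the averaged correlator we obtain only a stretched exponential bound.

**Idea of the proof.** The obstruction to localization is a non-negligible set of energies that resonate at two sites a distance $k$ apart. In that case an arc of the curve "eigenvalue as a function of phase" nearly coincides with an arc of its translate by $k\alpha$. Perturbative proofs exclude this by transversality inherited from $v$, which is not available here.

We show instead that such a coincidence propagates along the curve. It spreads to a large set of energies (§5), occurs on both increasing and decreasing arcs (§6), and passes through avoided crossings (§7). We then choose two extremal arcs and force two eigenvalues of one Jacobi matrix to cross (§8), which is impossible.

Crossing arcs of opposite slopes comes from Goldstein and Schlag [GS3], and the Wronskian separation of eigenvalues from [FSW]. A bound on the number of resonant clusters, and the resulting choice of a resonance-free annulus, also appear in [CSZ, HSY].

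## 2. Resonances

From now on $I,I'$ denote compact intervals in $\mathcal O$. Constants $c,C$ depend on $v$, $\alpha$ and these intervals. Scales are large, and are rounded to integers where needed. We write $t=\operatorname{Im}\theta$, and fix $t_*\le 1/4$ such that $v$ is holomorphic near $\{|t|\le4t_*\}$.

Let $H_\Lambda(\theta)$ be the restriction of $H_\theta$ to an interval $\Lambda$, and let $f_\Lambda=\det(E-H_\Lambda(\theta))$. Let $M_{a,b}(\theta,E)$ be the transfer matrix $U(a)\mapsto U(b)$, with the Hilbert–Schmidt norm. Put
$$g_n=\tfrac1{2n}\log\|M_{-n,n}\|.$$

We use three known facts. In the first two, $\sigma=\sigma(I)\in(0,1/2)$.

- **(F1)** [BG, GS1] For $E\in I$ and large $n$, the quantity $\frac1n\log\|M_{0,n}(\theta,E)\|$ is at most $L(E)+n^{-\sigma}$ for all $\theta\in\mathbb T$. It is at least $L(E)-n^{-\sigma}$ outside a set of measure $e^{-n^\sigma}$.
- **(F2)** [GS1, YZ, HZ] $L$ and the distribution function of $\nu$ are $\sigma$-Hölder near $I$.
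- **(F3)** [GJY; HSY, Theorem 1.1] The spectrum contains no subinterval of $\mathcal O$.

We need (F3) only to know that each component of $\mathcal O$ meets the resolvent set. It is therefore unnecessary when $L>0$ on the whole spectrum.

We also use **Cartan's estimate**. Let $\mathbb D$ be a disc of radius at most 1, and let $\phi$ be holomorphic with $|\phi|\le C$ on $2\mathbb D$. If $\sup_{\mathbb D}|\phi|\ge e^{-T}$ with $T\ge1$, then $|\phi|\ge e^{-CT^2}$ on $\mathbb D$ outside $CT$ discs of total radius at most $e^{-T}$.

Three inequalities will be used repeatedly. First, for $E_0\in I$, complex $|E-E_0|\le1$ and $|t|\le 2t_*$,
$$\tfrac1n\log\|M_{0,n}(\theta,E)\|\le L(E_0)+C(n^{-\sigma}+|E-E_0|^\sigma+|t|).\tag{2.1}$$
For real $\theta$ and all real $E$, this follows from (F1), (F2) and the trivial bound. Poisson majorization extends it to complex $E$, and the three lines theorem to complex $\theta$.

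Second, for real $\theta$ and $E\in I$, every solution satisfies
$$\|U(0)\|\le e^{n(L(E)-2g_n(\theta,E)+Cn^{-\sigma})}\max_\pm\|U(\pm n)\|.\tag{2.2}$$
Indeed, take $\|U(0)\|=1$ and a second solution $V$ with $\|V(0)\|=\det(U,V)=1$. Then $\|M_{-n,n}\|\le\|U(n)\|\|V(-n)\|+\|V(n)\|\|U(-n)\|$, and (F1) bounds $V(\pm n)$.

Third, for real $\theta,E$ and $0<\eta\le1$,
$$|f_{[a,b-1]}(\theta,E+i\eta)|\ge\tfrac12\eta^2\|M_{a,b}(\theta,E)\|.\tag{2.3}$$
The entries of $M_{a,b}$ are Dirichlet determinants. They have real zeros, so their moduli increase with $\eta$. Removing an endpoint multiplies such a determinant by a Green function, which is at most $1/\eta$.

**Definition.** Let $\mathcal R_n$ be the set of real $(\theta,E)$ for which some nonzero real solution satisfies
$$\|U(x)\|\le(1+1/n)\|U(0)\|\qquad(|x|\le n).$$
These sets decrease with $n$. Write $\mathcal R_n(E)$ for the section at $E$. For given $(\theta,E)$, a site $x$ is *$n$-resonant* if $\theta+x\alpha\in\mathcal R_n(E)$. It is *$n$-good* if $g_n(\theta+x\alpha,E)\ge L(E)-2n^{-\sigma}$, and *$n$-bad* otherwise. The doubly resonant energies form the sets
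$$\Sigma_I(n,R;y)=\{E\in I:\ \theta,\ \theta+y+j\alpha\in\mathcal R_n(E)\text{ for some }\theta\text{ and some }|j|\le R\}.$$

**Lemma 2.1.** *There is a constant $K$ such that the following hold for $E\in I$, large $n$, and every interval $\Lambda\subset\mathbb Z$ with $|\Lambda|\le e^{n^{\sigma/2}}$.*

*(a) Every real point within $e^{-Cn}$ of $\mathcal R_{2n}$ lies in $\mathcal R_n$. Suppose a nonzero real sequence solves the equation on $[x-n,x+n]$ up to errors $e^{-Cn}\|U(x)\|$, and $\|U\|$ is maximal there at $x$. Then $x$ is $n$-resonant.*

*(b) If $\theta\in\mathcal R_n(E)$, then $g_n(\theta+x\alpha,E)\le0.6L(E)$ for $|x|\le cn$.*

*(c) $\Lambda$ contains at most $Cn$ sites that are $n$-bad.*

*(d) Among any $K$ points of $\mathcal R_n(E)$, two satisfy $\|\theta-\theta'-x\alpha\|\le e^{-n^\sigma}$ for some $|x|\le n$. The $n$-resonant sites in $\Lambda$ are covered by $K$ intervals of radius $n$. For each $y$, the integers $j\in\Lambda$ with $E\in\Sigma_I(n,0;y+j\alpha)$ are covered by $K^2$ intervals of radius $2n$.*

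*(e) If $\theta\in\mathcal R_n(E)$, there is $\psi$ supported in $(-n,n)$ with $\|U(0)\|=1$, $\|\psi\|_\infty\le2$ and $\|(H_\theta-E)\psi\|\le e^{-cn}$.*

*(f) If $\Lambda=[-\ell,\ell]$ contains no $n$-resonant site, then $g_\ell(\theta,E)\ge L(E)-C(n^{-\sigma}+n/\ell)$.*

*Proof.* Part (a) follows from $\|M_{0,n}\|\le e^{Cn}$. For (b), inequality (2.2) gives $g_n\le L/2+Cn^{-\sigma}$, and a shift by $x$ changes $g_n$ by at most $C|x|/n$.

(c) Approximate $\|M_{-n,n}(\cdot,E)\|^2$ within 1 by a trigonometric polynomial of degree $Cn$. A sublevel set of this polynomial contains the phases for which $0$ is bad, and is contained in the exceptional set of (F1). Hence these phases are covered by $Cn$ arcs of length at most $e^{-n^\sigma}$. By the Diophantine condition, each arc contains at most one point $\theta+x\alpha$ with $x\in\Lambda$.

(d) By (b), $K$ points $\theta_i$ give $cKn$ points $\theta_i+x\alpha$ in these arcs. For large $K$, two of them lie in the same arc, and they have different $i$. This proves the first claim. It follows that there are fewer than $K$ points $\theta_i$ such that all of $\mathcal R_n(E)$ lies within $e^{-n^\sigma}$ of $\{\theta_i+x\alpha:|x|\le n\}$. The Diophantine condition gives the other two claims.

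(e) By (c), there are $cn$-good sites in each of the intervals $\pm[n/3,2n/3]$. By (2.2), the solution is at most $e^{-cn}$ at these sites. Cut it off there.

(f) We may assume $\ell\ge Cn$. Choose a good site $x\in[-\ell+n,-\ell+Cn]$, and take the solution most expanded by $M_{x-n,x+n}$. By (F1), $\|U(x+n)\|$ exceeds $\|U\|$ on $[x-n,x]$. For $x+n\le z\le\ell$, the maximum of $\|U\|$ on $[x-n,z]$ is then attained within $n$ of $z$, since otherwise it would be attained at a resonant site. So $\log\|U\|$ never falls by more than $Cn$ to the right of $x$.

By (c), some progression $x_j=x_0+jn$ has at most $C$ bad terms in $\Lambda$. Put $\phi_j=\log\|U(x_j)\|$ and $\gamma=n(L-Cn^{-\sigma})$. At a good term, (2.2) gives $\phi_j\le\max(\phi_{j-1},\phi_{j+1})-\gamma$. Along a run of good terms, the increments of $\phi_j$ are therefore first at most $-\gamma$ and then, with one exception, at least $\gamma$. At most $C$ increments are of the first kind. Summing gives total growth at least $2\ell\gamma/n-Cn$. ∎

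**Lemma 2.2.** *After enlarging $K$, the following hold for real $\theta$ and $|\Lambda|\le e^{n^{\sigma/3}}$.*

*(a) $H_\Lambda(\theta)$ has at most $K$ eigenvalues within $e^{-n}$ of any $E\in I$.*

*(b) At most $Cn$ eigenvalues in $I$ have a normalized eigenvector of modulus at least $e^{-n}$ at an endpoint of $\Lambda$.*

*Proof.* (a) Take a vector in the corresponding spectral subspace with $\max\|U\|=1$. It solves the equation at $E$ up to $e^{-n/2}$. By Lemma 2.1(a), its maximum is attained either within $cn$ of an endpoint or at a $cn$-resonant site. By Lemma 2.1(d), it is attained within $cn$ of one of $K+2$ fixed sites. For small $c$, the vector $U$ cannot vanish at all these sites. So the subspace has dimension at most $2K+4$.

(b) Cut such an eigenvector at a $Cn$-good site, at distance between $Cn$ and $C'n$ from that endpoint. By (2.2), its eigenvalue lies within $e^{-n}$ of the spectrum of a fixed box of length $O(n)$. Now apply (a) on a slightly larger energy interval. ∎

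## 3. Proof of Theorem 3

Let $\eta=2^{-r}|I|$ be small. Put $\eta_1=\eta^{4/\sigma}$ and $s=\lceil|\log\eta|^{2/\sigma}\rceil$. Replace $v$ by its Fourier truncation of degree $s$. Let $\nu_s$ be the $\theta$-average of the spectral measure of $\delta_0$ for the resulting operator on $[-s,s]$.

Let $z=E+i\eta_1$ with $E$ near $I$. Outside a set of phases of measure $e^{-s^\sigma}$, Cramer's rule, (F1), (2.1) and (2.3) bound the Green function of $H_{[-s,s]}$ from $0$ to $\pm s$ by $e^{-cs}$. By the resolvent identity, the Stieltjes transforms of $\nu$ and $\nu_s$ differ at $z$ by at most $\eta^2$. The same bound therefore holds, near $I$, for their Poisson smoothings at width $\eta_1$.

Smoothing changes the mass of an interval by at most $C\sqrt{\eta_1}$ plus the mass within $\sqrt{\eta_1}$ of its endpoints. For $\nu$ this is $O(\eta^2)$, by (F2). It is also $O(\eta^2)$ for $\nu_s$, because the mass of an interval longer than $\eta_1$ is at most $C$ times its smoothed mass. Hence
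$$|\nu(J)-\nu_s(J)|\le C\eta^2\quad\text{for all intervals }J\subset I.\tag{3.1}$$

Apart from at most $2s+1$ atoms, $\nu_s$ has density
$$\sum\big|\tilde f_{[-s,-1]}\tilde f_{[1,s]}/\partial_\theta\tilde f_{[-s,s]}\big|.$$
Here tildes refer to the truncated potential, and the sum is over the real zeros $\theta$ of $\tilde f_{[-s,s]}(\cdot,E)$. Each term is the modulus of a rational function of degree at most $s^C$ on an algebraic curve of degree at most $s^C$. By Bézout's theorem, $\mathbb R$ splits into at most $s^C$ intervals, on each of which the density is a sum of at most $s^C$ nonnegative monotone functions.

Partition $I$ into intervals $J$ of length $2\eta$, with halves $J_\pm$. For a monotone density, the sum $\sum_J|\int_{J_+}-\int_{J_-}|$ is at most the largest of these integrals. By (3.1) and (F2), all these integrals are $O(\eta^\sigma)$, as is the contribution of each $J$ containing a break point. Thus
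$$\sum_J|\nu(J_+)-\nu(J_-)|\le s^C\eta^\sigma+C\eta\le\eta^{\sigma/2}.$$
The dyadic averages of $\nu$ at scale $\eta$ therefore converge in $L^1(I)$, with error $O(\eta^{\sigma/2})$. They are bounded by $1/\eta$, so $\nu(S)\le|S|/\eta+C\eta^{\sigma/2}$. Choose $\eta\asymp|S|^{1/2}$. ∎

## 4. Spectral curves

Let $\mathcal C_\Lambda$ be the normalization of the curve $\{f_\Lambda(\theta,E)=0,\ |t|<4t_*\}$. It is a $|\Lambda|$-sheeted branched cover of the strip. Its points with $t=0$, called *real points*, form the graphs of the real-analytic eigenvalues
$$\lambda_1(\theta)<\dots<\lambda_{|\Lambda|}(\theta).$$
A real zero $\theta$ of $f_\Lambda(\cdot,E)$ is *increasing* or *decreasing* if the corresponding $\lambda_p'(\theta)$ is positive or negative. We need four properties of these curves.

**(C1)** On $\mathcal C_\Lambda$ we have $|E|\le C$ and $|\operatorname{Im}E|\le C_0|t|$. This follows from the numerical range.

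**(C2)** For bounded $E$, the function $f_\Lambda(\cdot,E)$ has at most $C|\Lambda|+C\log^+(1/d)$ zeros in $|t|\le2t_*$, where $d=\operatorname{dist}(E,\operatorname{spec}H_\Lambda(0))$. This is Jensen's formula: $1/f_\Lambda$ is a Green function up to sign, so $|f_\Lambda(0,E)|\ge d$.

**(C3)** If $\phi$ is smooth and subharmonic on $\mathcal C_\Lambda$ with $0\le\phi\le C$, then
$$\int_{|t|\le2t_*}|\nabla\phi|^2\le C|\Lambda|.$$
This is the Chern–Levine–Nirenberg argument: multiply $2|\nabla\phi|^2\le\Delta\phi^2$ by a cutoff $\chi(t)$ and integrate by parts. The Dirichlet integral is conformally invariant, so it can also be computed in the coordinate $E$.

**(C4)** Outside a set of $E$ of measure $C|\Lambda|\sqrt\epsilon$, the inequality $|\lambda_p(\theta)-E|\le\epsilon$ implies $\lambda_p(\theta')=E$ for some $|\theta'-\theta|\le\sqrt\epsilon$. To see this, cut $\mathbb T$ into arcs of length about $\sqrt\epsilon$, and remove the $\epsilon$-neighborhoods of the endpoints of their images under each $\lambda_p$.

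Fix a large constant $Q$. Let $\mathcal C_h$ be the curve for $\Lambda=[-2Qh,2Qh]$, and put
$$G_{h,y}(\theta,E)=\max\{g_h(\theta,E),\,g_h(\theta+y,E)\}.$$
This function is subharmonic on $\mathcal C_h$. By (C3), its Dirichlet integral is at most $Ch$, uniformly in $y\in\mathbb T$.

**Lemma 4.1.** *There is a set $\mathcal N_h$ with $|\mathcal N_h|\le e^{-h}$ such that the following hold for $E\in I$.*

*(a) If $E\notin\mathcal N_h$, then at most $Ch$ points of $\mathcal C_h\cap\{|t|\le2t_*\}$ lie over $E$. Suppose also that $\theta,\theta+y+j\alpha\in\mathcal R_{Qh}(E)$ with $|j|\le h/Q$. Then for each $|x|\le h/Q$ there is a real point $(\theta_x,E)\in\mathcal C_h$ with $\|\theta_x-\theta-x\alpha\|\le e^{-h}$ and $G_{h,y}(\theta_x,E)\le0.6L(E)$. These points are distinct.*

*(b) If $\theta$ is real and $G_{h,y}(\theta,E)\le0.9L(E)$, then $\theta+x\alpha$ and $\theta+y+x'\alpha$ lie in $\mathcal R_{h/Q}(E)$ for some $|x|,|x'|\le h$.*

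*Proof.* The count in (a) is (C2). Lemma 2.1(e) and (C4) give $\theta_x$ within $e^{-cQh}$ of $\theta+x\alpha$. For large $Q$, Lemma 2.1(a),(b) bound $G_{h,y}$ there. The points are distinct by the Diophantine condition. Part (b) is Lemma 2.1(f). ∎

## 5. Double resonances spread

**Lemma 5.1.** *Let $I\subset\operatorname{int}I'$. There are $\delta,C_1,T_0>0$ with the following property. If $T_0\le T\le h^\delta$ and $|\Sigma_I(h,h;y)|\ge e^{-T}$, then*
$$|\Sigma_{I'}(h',h';y+j\alpha)|\ge T^{-C_1}$$
*for some $h'\in[hT^{-C_1},h]$ and some $|j|\le2h$.*

*Proof.* Put $\ell=h/Q$ and $\rho=T^{-4/\sigma}$. After adding to $y$ a suitable $j\alpha$ with $|j|\le h$, we find $E_0\in I$ and a set
$$S\subset\big(\Sigma_I(Q\ell,\ell/Q;y)\setminus\mathcal N_\ell\big)\cap(E_0-\rho/2,E_0+\rho/2),\qquad |S|\ge e^{-2T}.$$
Write $G=G_{\ell,y}$ and
$$\Omega=\mathcal C_\ell\cap\{|E-E_0|<\rho,\ |t|<T^{-2}\}.$$
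Let $\mathcal K$ be the closure of the set of real points with $|E-E_0|<\rho/2$ and $G<0.7L(E_0)$. It is a finite union of arcs.

Let $\omega$ be the continuous function that equals 1 on $\mathcal K$, vanishes outside $\Omega$, and is harmonic on $\Omega\setminus\mathcal K$. Then $\Delta\omega=\mu_0-\mu_1$, where $\mu_0$ and $\mu_1$ are positive measures on $\partial\Omega$ and $\mathcal K$. Both have mass $\mathcal E=\int|\nabla\omega|^2$. Let $dA$ be the pullback of area measure from the $E$-plane.

*Step 1: the capacity is large.* Let $F(E)=(\sum\omega^2)^{1/2}$, summed over the points above $E$. We ignore components on which $E$ is constant. Then $F$ vanishes outside $|E-E_0|<\rho$, and $\int|\nabla F|^2\le\mathcal E$. By Lemma 4.1(a), $F\ge c\sqrt\ell$ on $S$. Since $S$ has logarithmic capacity at least $|S|/4$, we get $\mathcal E\ge c\ell/T$.

*Step 2: $\omega$ is not small on a sizeable area.* The function $|E-E_0|^2/\rho^2+T^2|t|$ is at least 1 on $\partial\Omega$ and at most $1/4$ on $\mathcal K$. Pairing it with $\Delta\omega$ gives
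$$\tfrac34\mathcal E\le4\rho^{-2}\int\omega\,dA+2T^2\int_{t=0}\omega\,d\theta.$$
The mean number of eigenvalues of $H_\Lambda$ in an interval $J$ is at most $|\Lambda|\nu(J)+4$. By (F2), the last term is therefore at most $C\ell T^{-2}$. By (C2), $\int_\Omega dA\le C\ell\rho^2$.

Set $s=C'T^{-2}$ with $C'$ a large constant, and $\omega_s=(\omega-s)_+$. For large $T$ we obtain
$$\int\omega_s\,dA\ge c\rho^2\ell/T.$$

*Step 3: the same holds on the real points.* The function $C_0^2|t|-(\operatorname{Im}E)^2$ is nonnegative by (C1), and it vanishes on $\mathcal K$. Off $\mathcal K$, the function $\omega_s$ is subharmonic. Pairing the first with the Laplacian of the second gives
$$C_0^2\int_{t=0}\omega_s\,d\theta\ge\int\omega_s\,dA.$$
So the real points with $\omega>s$ have total $\theta$-length at least $c\rho^2\ell/T$.

*Step 4: these points are doubly resonant.* By (2.1), $G\le L(E_0)+CT^{-2}$ on $\bar\Omega$. The maximum principle improves this to
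$$G\le L(E_0)+CT^{-2}-0.3L(E_0)\,\omega.$$
For large $C'$, the points from Step 3 therefore satisfy $G\le L(E)-T^{-2}$. Put $h'=\rho^3\ell$. If $\delta$ is small, Lemma 2.1(f) shows that their energies lie in $\Sigma_{I'}(2h',2\ell;y)$. By Lemma 2.1(a), the $e^{-Ch'}$-neighborhoods of these energies lie in $\Sigma'=\Sigma_{I'}(h',2\ell;y)$.

Fix $\theta$ and a constant $C''\gg C$. By Lemma 2.2(b), all but $O(h')$ of the corresponding normalized eigenvectors $\psi$ are smaller than $e^{-C''h'}$ at the endpoints. These satisfy $\|1_{\Sigma'}(H_\theta)\psi\|^2\ge1/2$. Summing over them and integrating in $\theta$ gives
$$c\rho^2\ell/T\le Ch'+C\ell\,\nu(\Sigma').$$
Hence $\nu(\Sigma')\ge c\rho^2/T$, and Theorem 3 gives $|\Sigma'|\ge T^{-C}$. Finally, split $[-2\ell,2\ell]$ into $C\rho^{-3}$ intervals of radius $h'$ and choose the one contributing most. ∎

**Corollary 5.2.** *Let $I\subset\operatorname{int}I'$. There are $\delta,C>0$ such that the following hold for every $A$, all large $h$ and all $y$.*

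*(a) If $|\Sigma_I(h,0;y)|\ge e^{-h^\delta}$, then $|\Sigma_{I'}(h^{1/2},7h;y)|\ge(\log\log h)^{-C}$.*

*(b) The integers $|j|\le h^A$ with $|\Sigma_I(h,0;y+j\alpha)|\ge e^{-h^\delta}$ are covered by $(\log\log h)^C$ intervals of radius $20h$.*

*Proof.* For (a), apply Lemma 5.1 three times on nested intervals, with $T=h^\delta$, then $T=C\log h$, then $T=C\log\log h$.

For (b), take a maximal $20h$-separated set of such $j$ and apply (a) to each of them. By Lemma 2.1(d), an energy belongs to at most $K^2$ of the resulting subsets of $I'$. ∎

## 6. Both slopes occur

Let $W_I(h,y)$ be the set of $E\in I$ over which $\mathcal C_h$ has both an increasing and a decreasing real point with $G_{h,y}\le0.9L(E)$.

**Proposition 6.1.** *Suppose $I$ contains an interval disjoint from the spectrum. Let $q$ be large, and suppose*
$$p:=|\Sigma_I(q^{1/2},20q^{1/4};y)|\ge(\log q)^{-1/2}.$$
*Then $|W_I(h,y)|\ge cp$ for some $h\in[q^{0.3},q^{0.4}]$.*

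*Proof.* For dyadic $h$ in this range, put
$$S_h=\Sigma_I(Qh,h/Q;y),\qquad S_h'=\Sigma_I(h/Q,2h;y).$$
Then $|S_h|\ge p$. We first choose $h$ so that $S_h'\setminus S_h$ is small.

Fix $E$. By Lemma 2.1(d), the integers $|j|\le q$ with $E\in\Sigma_I(q^{1/4},0;y+j\alpha)$ lie in $K^2$ intervals $O$ of radius $2q^{1/4}$. Let $d(O)=\operatorname{dist}(0,O)$. Let $n(O)$ be the supremum of those $n$ for which $E\in\Sigma_I(n,0;y+j\alpha)$ for some $j\in O$.

If $E\in S_h'\setminus S_h$, then $h$ is within a constant factor of some $d(O)$ or some $n(O)$. This happens for a bounded number of dyadic $h$. We can therefore fix $h$ with
$$|S_h'\setminus S_h|\le C/\log q.$$

Choose a bounded Lipschitz function $\tilde L$ with $|\tilde L-L|\le0.01L$ on $I$. Choose an even cutoff $\chi$ supported in $|t|\le t_*$, with $\chi(0)=1$. On $\mathcal C_h$ define
$$\Phi=\chi(t)\big(0.8\tilde L(\operatorname{Re}E)-G_{h,y}\big)_+.$$
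By (C3), applied also to $C+t$ and $C+\operatorname{Re}E$, the Dirichlet integral of $\Phi$ is at most $Ch$. For $\operatorname{Im}E>0$ put
$$Z_\pm(E)=\Big(h^{-1}\sum_{\pm t>0}\Phi^2\Big)^{1/2},\qquad Z=Z_+-Z_-,$$
where the sums run over the points above $E$. None of these points has $t=0$. So $Z$ is continuous on the upper half-plane, and its Dirichlet integral is at most $C$. By the trace inequality, its boundary values satisfy
$$\iint_{I\times I}\frac{|Z(E)-Z(E')|^2}{|E-E'|^2}\,dE\,dE'\le C.\tag{6.1}$$

At all but finitely many real $E$, the increasing real zeros contribute to $Z_+^2$ and the decreasing ones to $Z_-^2$. The nonreal zeros come in conjugate pairs and contribute equally to both. Lemma 4.1 therefore gives, up to finite sets,
$$Z=0\ \text{ on } I\setminus S_h',\qquad |Z|\ge c_1\ \text{ on } S_h\setminus(W_I\cup\mathcal N_h).$$
By Lemma 2.1(e), the first set contains a fixed interval outside the spectrum. We may assume $|W_I|\le p/4$, so the second set has measure at least $p/2$.

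Let $m$ be the measure of $\{E\in I:0<|Z|<c_1\}$. Replacing $Z$ by the monotone rearrangement of $|Z|$ does not increase the integral in (6.1) [GR]. For that monotone function, the integral is at least $c_1^2\log(cp/m)$. Hence $m\ge cp$. On the other hand,
$$m\le|W_I|+|\mathcal N_h|+|S_h'\setminus S_h|\le |W_I|+C/\log q.$$
The claim follows. ∎

## 7. Passing through an avoided crossing

The next lemma says that a strong double resonance persists, in weaker form, along an eigenvalue curve throughout a small window.

**Lemma 7.1.** *There is $B=B(I)$ such that the following holds for each $\eta\in(0,1)$ and all large $m$. Let $\varrho=e^{-m^\eta}$, $E_*\in I$ and $\theta_*,y_1,y_2\in\mathbb T$. There are an interval $\Lambda$ with $[-m,m]\subset\Lambda\subset[-m^B,m^B]$ and a set $\mathcal N$ with $|\mathcal N|\le e^{-m}$, which have this property.*

*Let $a\in\{1,2\}$, $E\notin\mathcal N$ and $|E-E_*|,|\theta_0-\theta_*|\le\varrho$. Suppose $(\theta_0,E)$ and $(\theta_0+y_a,E)$ each have an $m^B$-resonant site in $[-2m,2m]$. Then one of the ordered eigenvalues $\lambda(\theta)$ of $H_\Lambda(\theta)$ satisfies:*

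*(i) $\lambda(\theta')=E$ for some $|\theta'-\theta_0|\le e^{-m}$;*

*(ii) for all real $|\theta-\theta_*|\le2\varrho$, the points $(\theta,\lambda(\theta))$ and $(\theta+y_a,\lambda(\theta))$ each have an $m^2$-resonant site in $[-m^B,m^B]$.*

*Proof.* *Step 1: choice of boxes.* Put $s=m^{\eta/2}$, $b=2\cdot4^{K^2+1}$ and $B=2(b+1)^{3K+1}$. Consider the three phases $\theta_*$, $\theta_*+y_1$, $\theta_*+y_2$ at energy $E_*$. By Lemma 2.1(d), their $s$-resonant sites in $[-m^B,m^B]$ lie in $3K$ intervals of radius $s$. So there is $d=m^{2(b+1)^i}$, with $0\le i\le3K$, such that no such site satisfies $d<|x|\le3D$, where $D=d^b$.

For each of the three phases we choose a box between $[-D,D]$ and $[-2D,2D]$. To choose its left end, take a $2s$-good site $x$ near $-3D/2$. One of the two solutions with $U(x-2s)=(1,0)$ or $(0,1)$ is exponentially larger at $x+2s$ than anywhere on $[x-2s,x]$. Start the box so that this is its Dirichlet solution. Choose the right end in the same way. Let $\Lambda$ be the box for $\theta_*$.

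Now move the phase of one of these boxes by a real amount at most $\sqrt\varrho$. Take any nonzero vector in its spectral subspace for $|E-E_*|\le\sqrt\varrho$. It solves the unperturbed equation up to a relative error much smaller than $e^{-Cs}$. By the choice of the ends, the maximum of $\|U\|$ is attained farther than $s$ from them. By Lemma 2.1(a), it is attained at an $s$-resonant site, and hence in $[-d,d]$.

This has two consequences. First, each eigenvalue in this range has a $D/2$-resonant site in $[-d,d]$. Second, two such eigenvalues $\lambda,\lambda'$ differ by at least $e^{-C'd}$. Otherwise every unit vector in the span of their eigenvectors would have $\|U(0)\|\ge e^{-Cd}$. The Wronskian of the two eigenvectors at 0 would then be at least $e^{-2Cd}$. But Green's identity bounds it by $|\lambda-\lambda'|$, a contradiction for $C'>2C$.

Consequently these eigenvalues extend holomorphically to discs of radius $e^{-Cd}$ around real phases.

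*Step 2: a dichotomy.* Fix $a$, and consider the boxes for $\theta_*$ and $\theta_*+y_a$. By Lemma 2.2(a), each has a circle around $E_*$, of radius between $C\varrho$ and $C'\varrho$, at distance at least $C\varrho$ from its spectrum. For complex $|\theta-\theta_*|<10\varrho$, the eigenvalues inside these circles are thus the roots of two monic polynomials of degree at most $K$ with holomorphic coefficients.

Consider the $N\le K^2$ differences $\Delta(\theta)$ between a root of the first polynomial and a root of the second. Let $e_0=1,e_1,\dots,e_N$ be their elementary symmetric functions. These are bounded and holomorphic. Put
$$t_l=-\log\sup_{|\theta-\theta_*|\le3\varrho}|e_l|.$$
There is $T=d^{2\cdot4^i}$, with $0\le i\le K^2$, such that $(T,T^4]$ contains no $t_l$. Note that $T^4\le D$.

Let $l$ be the largest index with $t_l\le T$. Then $|e_{l'}|\le e^{-T^4}$ for $l'>l$. By Cartan's estimate, $|e_l|\ge e^{-CT^2}$ on $[\theta_*-3\varrho,\theta_*+3\varrho]$ outside a set $X$ of measure at most $CTe^{-T}$. We may assume that all components of the complement of $X$ have length at least $e^{-T}$. Substituting a root into $\sum_j(-1)^je_jz^{N-j}=0$ shows that, off $X$,
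$$|\Delta(\theta)|\le e^{-T^3}\quad\Longrightarrow\quad|\Delta(\theta)|\le e^{-cT^4}.\tag{7.1}$$

*Step 3: continuation.* Suppose one real-analytic difference $\Delta$ satisfies $|\Delta|\le e^{-T^3}$ at a point off $X$. By (7.1) and continuity, $|\Delta|\le e^{-cT^4}$ on the whole component containing that point. Apply the two-constants theorem on discs of radius $2T^2e^{-T}\ll e^{-Cd}$. It gives
$$|\Delta|\le e^{-cT^4/\log T}\le e^{-T^3}$$
within distance $T^2e^{-T}$ of the component. This reaches the adjacent components, where (7.1) restores the stronger bound. By induction, $|\Delta|\le e^{-T^3}$ for all real $|\theta-\theta_*|\le2\varrho$.

Let $\mathcal N$ consist of the images of $X$ under the eigenvalues of $H_\Lambda$, for both values of $a$, together with the exceptional set of (C4) for $\epsilon=e^{-cD}$. Under the hypothesis of the lemma, Lemma 2.1(e) gives an eigenvalue within $e^{-cD}$ of $E$ in both boxes. Then (C4) gives (i), with $\theta'\notin X$ and $|\Delta(\theta')|\le Ce^{-cD/2}$. The continuation argument, Step 1 and Lemma 2.1(a) give (ii). ∎

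## 8. Both slopes cannot occur

**Proposition 8.1.** *For each $I$ there is $P$ such that the following holds for every $A$ and all large $h$. If $y=k\alpha$ with $h^3\le|k|\le h^A$, then $|W_I(h,y)|<h^{-1/P}$.*

*Proof.* Put $n=\lceil h^{1/P}\rceil$, with $P$ fixed in Step 2, and suppose $|W_I|\ge1/n$. We write $h^{O(1)}$ for powers of $h$ whose exponents may depend on $A$. Put
$$\varepsilon_l=\exp\big(-n^{\sigma/3^{l+1}}\big),\qquad 0\le l\le l_*:=4K+10,\qquad\varepsilon_*=\varepsilon_{l_*}.$$
Thus $|\log\varepsilon_l|=|\log\varepsilon_{l+1}|^3$, and each $\varepsilon_l$ is smaller than any fixed power of $1/h$.

**Step 1: branches.** Let $\tilde f$ be the determinant for $[-n,n-1]$ with $v$ replaced by its Fourier truncation of degree $n^2$. Then $|\tilde f-f_{[-n,n-1]}|\le1$ for $|t|\le2t_*$ and bounded $E$.

Outside a set $\mathcal Z$ of at most $n^C$ complex energies, the zeros of $\tilde f(\cdot,E)$ are given locally by at most $n^C$ distinct holomorphic functions $\xi(E)\in\mathbb C/\mathbb Z$. We call them *branches*. By Bézout's theorem, we may include in $\mathcal Z$ the zeros of those differences $\xi_1'-\xi_2'$ that do not vanish identically. A branch takes each value modulo 1 at most $2n$ times. So Bloch's theorem gives
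$$|\xi'(E)|\le Cn/\operatorname{dist}(E,\mathcal Z).$$

On a real interval free of $\mathcal Z$, a branch is either real or nowhere real. The derivatives of the real branches are totally ordered there. They satisfy $|\xi'|\ge c$, since eigenvalues are Lipschitz in $\theta$.

**Step 2: scales and a window.** With $\delta$ as in Corollary 5.2, let
$$\mathcal Y=\{|j|\le h^2:\ |\Sigma_I(n^{1/\delta},0;y+j\alpha)|\ge e^{-n}\}.$$
By Corollary 5.2(b), $|\mathcal Y|\le n^{2/\delta}$.

Partition $I$ into intervals $J$ of length $\rho\asymp n^{-C_2}$, and let $\mathbb D$ be the concentric disc of radius $\rho$. Let $h_0\ge n^{2/\delta}$ be a power of $n$ such that $\{x\alpha:|x|\le h_0\}$ is $\rho^2$-dense in $\mathbb T$. Put
$$h_{i+1}=h_i^{B+1}\quad\text{for } i<i_*:=3K^2+K+1.$$
Choose $P$ so that $h_{i_*}^2\le h$. By a *pair* $(m,y')$ we mean either $(Qn,0)$ or $(h_i,y+j\alpha)$ with $0\le i\le i_*$ and $|j|\le h^2$.

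Discard $J$ in either of two cases:

- $\operatorname{dist}(J,\mathcal Z)<n^3\rho$;
- the Dirichlet integral of $G_{m,y'}$ on the part of $\mathcal C_m\cap\{|t|\le 2t_*\}$ over $\mathbb D$ exceeds $m/n^2$, for the pair $(Qn,0)$ or for a pair with $j\in\mathcal Y$.

By (C3), at most $n^C$ intervals are discarded, with $C$ independent of $C_2$ and $P$. Fix $C_2\ge C+2$. Then some remaining $J$ satisfies $|W_I\cap J|\ge c\rho/n$. Fix this $J$ and call its center $E_0$. Each branch varies by at most $C/n^2$ on $3\mathbb D$.

A *line* is a function $\xi+x\alpha$, where $\xi$ is a branch and $|x|\le2h^A$. Two lines are *$\varepsilon$-close* if they are within $\varepsilon$ of each other on all of $\mathbb D$. Cartan's estimate gives:

**(8.1)** If two lines are not $\varepsilon_{l+1}$-close, they are more than $\sqrt{\varepsilon_l}$ apart on $\mathbb D$, outside $n$ discs of total radius at most $\varepsilon_{l+1}$.

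**Step 3: true zeros follow lines.** Let $E\in\mathbb D$ and $|t|\le1/n$. We claim:

**(8.2)** If $|f_{[-n,n-1]}(\theta,E)|\le e^{1.5nL(E_0)}$, then $\theta$ is within $\varepsilon_0$ of $\xi(E)$ for some branch $\xi$. The branch can be taken real if $(\theta,E)$ is real.

By (F1) and (2.3), there is a point within $C/n$ of $(\theta,E)$ where $\log|\tilde f|\ge2nL(E_0)-Cn^{1-\sigma}$. By (2.1), $\log|\tilde f|\le2nL(E_0)+Cn^{1-\sigma}$ on a ball ten times larger. Restrict $\tilde f$ to the complex line through the two points. By Jensen's formula it has $O(n^{1-\sigma})$ zeros nearby. Factoring them out and using Harnack's inequality gives a zero within $e^{-cn^\sigma}$ of $(\theta,E)$. If $(\theta,E)$ is real, self-adjointness then gives a real zero $(\theta,E')$ within $Ce^{-cn^\sigma}$. The bound on $\xi'$ proves (8.2).

By Lemma 2.1(b), statement (8.2) applies to every $\theta\in\mathcal R_n(E)$.

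It also shows that every zero of $f_\Lambda(\cdot,E)$ with $|t|\le1/n$ lies within $\varepsilon_0$ of a line, and of a real line if the zero is real. Here and below, $\Lambda\subset[-h^2,h^2]$ and $|\Lambda|\ge2n$. To see this, take a subinterval $\Lambda'\subset\Lambda$ of length $2n$, centered as nearly as possible at the maximum of the eigenvector. The Poisson formula on $\Lambda'$ and (2.1) give $|f_{\Lambda'}|\le e^{nL(E_0)+o(n)}$.

Call the discs in (8.1) for $l=0$, taken over all pairs of lines, the *holes*. Join two lines if they are $\varepsilon_1$-close. The *tube* of a real line $\xi$ is the union of the $2\varepsilon_0$-neighborhoods of the lines in its connected component for this relation. The tube has width $h^{O(1)}\varepsilon_1$ and is symmetric under conjugation. When $E$ moves in $\mathbb D$ and avoids the holes, a zero of $f_\Lambda$ in the tube stays in the tube.

Suppose $E\in J$ and the segment $[E,E+i\varepsilon_2]$ misses the holes. Over the top of the segment, the tube lies in the half-plane $\xi'(E)\,t>0$. No zero is real when the energy is nonreal, so the zeros in the tube remain in that half-plane as we descend. Conjugation symmetry now gives:

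**(8.3)** At such $E$, the zeros in the tube of $\xi$ are real. The simple ones are increasing or decreasing according as $\xi$ is.

**Step 4: propagation along a line.** For a real branch $\xi$ and a pair $(m,y')$, let $F(\xi,m,y')$ be the set of $E\in J$ for which some $\theta$ within $\varepsilon_0$ of $\xi(E)$ satisfies $\theta,\theta+y'\in\mathcal R_{Qm}(E)$. Call $(\xi,m,y')$ *present* if $|F|\ge\varepsilon_2$. If $(\xi,h_i,y+j\alpha)$ is present, then $j\in\mathcal Y$. So the Dirichlet bound of Step 2 applies to every present triple. We claim:

**(8.4)** Let $(\xi,m,y')$ be present. For all $E\in J$ outside a set of measure $2\varepsilon_2$, there are $|x|,|j|\le2m$ and $\theta$ within $h^{O(1)}\varepsilon_1$ of $\xi(E)+x\alpha$ such that $\theta,\theta+y'+j\alpha\in\mathcal R_{m/Q}(E)$.

Suppose not. Then the conclusion fails on a set $F_2$, with $|F_2|\ge\varepsilon_2$, on which (8.3) applies. Let $F_1=F\setminus\mathcal N_m$. Choose $E_1\in F_1$, $E_2\in F_2$ and $z\in\mathbb D$ uniformly and independently. The polygonal path $E_1\to z\to E_2$ meets a hole with probability at most $h^{O(1)}\sqrt{\varepsilon_1}/\varepsilon_2=o(1)$.

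Along a path that misses the holes, continue the $\asymp m$ zeros given by Lemma 4.1(a) at $E_1$. They stay in the disjoint tubes of the lines $\xi+x\alpha$, $|x|\le m/Q$, and they end at real points. Along each of them, $G_{m,y'}$ starts at a value at most $0.6L$. By Lemma 4.1(b), it ends at a value greater than $0.9L$.

Let $\Gamma(E)^2$ be the sum of $|\nabla_EG_{m,y'}|^2$ over the points above $E$ with $|t|\le2t_*$. By Cauchy–Schwarz, the integral of $\Gamma$ along the path is at least $c\sqrt m$. Averaging over paths gives
$$c\sqrt m\le\int_{\mathbb D}\Gamma\,(u_1+u_2),\qquad u_a(\zeta)=\frac1{|F_a|}\int_{F_a}\frac{dE}{|\zeta-E|}.$$
We have
$$\|u_a\|_{L^2(\mathbb D)}^2\le \frac C{|F_a|^{2}}\iint_{F_a\times F_a}\log\frac{C}{|E-E'|}\le C|\log\varepsilon_2|\le n,$$
while $\|\Gamma\|_{L^2(\mathbb D)}^2\le m/n^2$. This is a contradiction, and (8.4) follows.

Call $E\in J$ *generic* if all of the following hold.

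- Statement (8.3) applies at $E$, and all real zeros of all $f_\Lambda(\cdot,E)$ are simple.
- Any two lines within $\sqrt{\varepsilon_1}$ of each other at $E$ are $\varepsilon_2$-close.
- No increasing line is within $h\varepsilon_2$ of a decreasing line at $E$.
- The conclusion of (8.4) holds at $E$ for every present triple, and $E\notin F(\xi,m,y')$ for every other triple.

The non-generic energies have measure at most $h^{O(1)}\varepsilon_2<\varepsilon_3$. At a generic energy, a real zero of $f_\Lambda$ within $C\varepsilon_2$ of a real line has the same direction as that line.

**Step 5: a stable family of lines.** Call a real branch $\xi$ *active* if $(\xi,Qn,0)$ is present. At a generic $E$, every point of $\mathcal R_{Q^2n}(E)$ is within $\varepsilon_0$ of an active branch.

Apply (8.4) and Lemma 2.1(d) at one generic energy. This shows that among any $K$ active branches, two are $\varepsilon_2$-close after a shift by $x\alpha$ with $|x|\le Cn$. So the active branches split into fewer than $K$ *classes*, such that members of one class are $2\varepsilon_2$-close after such a shift.

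Let $\mathcal X$ be the set of $|x|\le h$ such that $\xi_1+x\alpha$ is $2\varepsilon_2$-close to $\xi_2$ for some active $\xi_1,\xi_2$. By the Diophantine condition, $\mathcal X$ lies in $K^2$ intervals of length $Cn$.

Put $R_i=(i_*+2-i)h$. Let $\mathcal B_i$ be the set of real branches $\xi$ such that $(\xi,h_i,y+j\alpha)$ is present for some $|j|\le R_i$. These sets consist of active branches and decrease with $i$. Each of them contains an increasing and a decreasing branch. To see this, apply Lemma 4.1(b) and (8.2) at a generic point of $W_I\cap J$.

By pigeonholing, fix $i<i_*$ such that:

- $\mathcal B_i$ and $\mathcal B_{i+1}$ meet the same classes;
- $\mathcal X$ has no element with $h_i<|x|\le8h_{i+1}$.

Put $R=R_{i+1}+2h_{i+1}$ and
$$\mathcal F=\{\xi+x\alpha:\ \xi\in\mathcal B_i,\ |x|\le h^2/2\}.$$
We have two complementary properties.

**(W)** Let $E$ be generic and $|j|\le R$. Suppose $(\theta,E)$ and $(\theta+y+j\alpha,E)$ each have an $h_i^2$-resonant site in $[-h_{i+1},h_{i+1}]$. Then $\theta$ is within $\varepsilon_0$ of a line of $\mathcal F$, and $\theta+y+j\alpha$ is within $\varepsilon_0$ of a line of $\mathcal F+y$.

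This follows from (8.2) and genericity, since $R+2h_{i+1}\le R_i$.

**(S)** For each $\xi\in\mathcal B_i$ there are lines $\hat\xi=\xi+x\alpha$ and $\check\xi=\xi+y+x'\alpha$, with $|x|,|x'|\le Ch$, such that the following holds at every generic $E$. There are $\theta$ within $C\varepsilon_2$ of $\hat\xi(E)$ and $|j|\le R$ for which $(\theta,E)$ and $(\theta+y+j\alpha,E)$ each have an $h_i^B$-resonant site in $[-h_i,h_i]$. The same holds with $\check\xi$ and $-y-j\alpha$ in place of $\hat\xi$ and $y+j\alpha$.

To prove (S), replace $\xi$ by a member of its class that lies in $\mathcal B_{i+1}$, with $(\xi,h_{i+1},y+j_0\alpha)$ present. By (8.4), there are two points of $\mathcal R_{h_{i+1}/Q}(E)$, near
$$\xi(E)+x\alpha\quad\text{and}\quad\xi(E)+y+(x+j_0+j)\alpha,$$
where $|x|,|j|\le2h_{i+1}$. Both points are near active branches. Hence $x\in\mathcal X$, and so $|x|\le h_i$. Likewise, the values of $x+j_0+j$ at two generic energies differ by an element of $\mathcal X$ of size at most $8h_{i+1}$, and hence by at most $h_i$. Take $\hat\xi=\xi$, and let $x'$ be one of these values.

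**Step 6: two extremal lines.** Let $\xi_0$ be an increasing branch in $\mathcal B_i$ with the smallest derivative. Given $\xi_s$, choose if possible an increasing $\xi_{s+1}\in\mathcal B_i$ and $|x|\le h^2$ with
$$\sup_J\|\xi_{s+1}+y+x\alpha-\xi_s\|\le10^s\varepsilon_*.$$
This process stops at some $s<K$. Otherwise two terms would lie in the same class, giving $\|(rk+x)\alpha\|\le C\varepsilon_*$ with $1\le r\le K$ and $|x|\le Ch^2$. Since $h^3\le|k|\le h^A$, this contradicts the Diophantine condition.

Put $\xi^+=\hat\xi_s$ for the last $s$. The oscillation of $\xi_s-\xi_0$ on $J$ is at most $\frac29 10^s\varepsilon_*$. Let $\zeta\in\mathcal F+y$ be increasing. Then $\sup_J\|\zeta-\xi^+\|>10^s\varepsilon_*$. Moreover, either $\zeta'\ge\xi_s'$ on $J$, or $\xi_0'\le\zeta'\le\xi_s'$ on $J$. Hence:

**(8.5)** $\zeta$ is not $\varepsilon_*$-close to $\xi^+$. Either $\zeta-\xi^+$ is nondecreasing on $J$, or $\|\zeta-\xi^+\|\ge\varepsilon_*/2$ on all of $J$.

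Repeat the construction with decreasing branches, starting from the smallest $|\xi'|$ and using $-y$ in place of $y$. Let $\xi^-=\check\xi_s+x\alpha$ for the last term. Choose $|x|\le h_0$ so that
$$\xi^-(E_*)=\xi^+(E_*)=:\theta_*$$
at some $E_*$ in the middle third of $J$. This is possible because $\xi^+-\check\xi_s$ increases by at least $c\rho$ there. The analogue of (8.5), with "nonincreasing", holds for $\xi^-$ and every decreasing $\zeta\in\mathcal F$.

Call the increasing lines of $\mathcal F+y$ and the decreasing lines of $\mathcal F$ *forbidden*. For $4\le l<l_*$ and $E\in J_l:=E_*+[\varepsilon_l,2\varepsilon_l]$, put
$$V(E)=[\xi^-(E)-\varepsilon_3,\ \xi^+(E)+\varepsilon_3].$$
We claim that for some $l$, no forbidden line meets $V(E)$ at any $E\in J_l$.

A forbidden line that meets one of these intervals passes within $h^{O(1)}\varepsilon_{l_*-1}$ of $\theta_*$ at $E_*$. By the class structure and the Diophantine condition, such lines form at most $2K$ groups of mutually $C\varepsilon_2$-close lines.

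Suppose an increasing group meets $V$ over both $J_l$ and $J_{l'}$, where $l'\ge l+2$. Let $\zeta$ be a member. By (8.5), $\zeta-\xi^+$ is nondecreasing. It is at least $-h^{O(1)}\varepsilon_l$ at a point of $J_l$, and at most $2\varepsilon_3$ at a point of $J_{l'}$. So $|\zeta-\xi^+|<\sqrt{\varepsilon_l}$ on an interval of length at least $\varepsilon_{l+2}/2$. This contradicts (8.1) and (8.5). The same argument applies to decreasing groups.

Each group therefore rules out at most two values of $l$, and the claim follows. Fix such an $l$.

**Step 7: two eigenvalues cross.** We apply Lemma 7.1 at $(\theta_*,E_*)$ with $m=h_i$ and $\varrho=\varepsilon_*$. Choose a generic $E\in J_l$ outside its exceptional sets $\mathcal N$ for all choices
$$(y_1,y_2)=(y+j_1\alpha,\,-y-j_2\alpha),\qquad |j_1|,|j_2|\le R.$$
This is possible because $\varepsilon_3+h^{O(1)}e^{-h_i}<\varepsilon_4$.

By (S) and Lemma 7.1, there are a single box $\Lambda$, two of its ordered eigenvalues $\lambda_+,\lambda_-$, and points $\theta^\pm$ within $C\varepsilon_2$ of $\xi^\pm(E)$, such that
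$$\lambda_\pm(\theta^\pm)=E.$$
Since $\xi^+(E)-\xi^-(E)\ge c\varepsilon_l$, we have $\theta^-<\theta^+$.

By Lemma 7.1(ii) and (W), every zero of $\lambda_+-E$ in $[\theta^-,\theta^+]$ is within $\varepsilon_0$ of a line of $\mathcal F$. That line meets $V(E)$, so it is not forbidden, and is therefore increasing. Hence all these zeros are increasing, and $\lambda_+<E$ on $[\theta^-,\theta^+)$.

Likewise, every zero of $\lambda_--E$ in this interval is near a line of $\mathcal F+y$, and is therefore decreasing. So $\lambda_-<E$ on $(\theta^-,\theta^+]$.

Thus $\lambda_+-\lambda_-$ is negative at $\theta^-$ and positive at $\theta^+$. This is impossible for two ordered eigenvalues of $H_\Lambda$. ∎

## 9. Proofs of Theorems 1 and 2

**Proposition 9.1.** *For each $I$ there is $\delta>0$ such that, for every $A$, all large $q$ and all $q^3\le|k|\le q^A$,*
$$|\Sigma_I(q,0;k\alpha)|<e^{-q^\delta}.$$

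*Proof.* By (F3), choose a compact interval $I'\subset\mathcal O$ whose interior contains both $I$ and an interval outside the spectrum. If the bound fails, Corollary 5.2(a) gives
$$|\Sigma_{I'}(q^{1/2},7q;k\alpha)|\ge(\log\log q)^{-C}.$$
Apply Corollary 5.2(b) on $I'$ at scale $q^{1/4}$. The integers $j$ outside the resulting intervals contribute measure at most $15qe^{-q^c}$. So for some $|j|\le8q$,
$$|\Sigma_{I'}(q^{1/2},20q^{1/4};(k+j)\alpha)|\ge(\log\log q)^{-C}.$$
Proposition 6.1 gives $h\in[q^{0.3},q^{0.4}]$ with $|W_{I'}(h,(k+j)\alpha)|\ge(\log\log q)^{-C}$. Since $h^3\le|k+j|\le h^{4A}$, this contradicts Proposition 8.1. ∎

**From energies to phases.** Let $q^3\le|k|\le q^5$. Suppose $\theta,\theta+k\alpha\in\mathcal R_q(E)$ for some $E\in I\subset\operatorname{int}I'$. For small $c'$, Lemma 2.1(a) puts the $e^{-Cc'q}$-neighborhood of $E$ inside $\Sigma'=\Sigma_{I'}(c'q,0;k\alpha)$. The vector $\psi$ of Lemma 2.1(e) then satisfies $\|\psi-1_{\Sigma'}(H_\theta)\psi\|\le1/4$ and $\|\psi\|^2\le Cq$. Hence
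$$\|1_{\Sigma'}(H_\theta)\delta_0\|^2+\|1_{\Sigma'}(H_\theta)\delta_{-1}\|^2\ge c/q.$$
By Theorem 3 and Proposition 9.1, the set of such $\theta$ has measure at most $Cq\,\nu(\Sigma')\le e^{-q^c}$.

**The decay estimate.** Take $q=|m|^{1/4}$. Outside a set of phases of measure $e^{-|m|^c}$, for every $E\in I$, all $q$-resonant sites in $[-2|m|,2|m|]$ lie within $q^3$ of a single site $x_E$.

For $z\in\{0,m\}$, apply Lemma 2.1(f) and (2.2) with center $z$ and radius $\min(|z-x_E|,|m|)-q^3-1$, whenever this radius is positive. The two minima add up to at least $|m|$. So for these phases, every solution at every $E\in I$ satisfies
$$\|U(0)\|\,\|U(m)\|\le e^{-L(E)|m|+|m|^{1-c}}\max_{|x|\le2|m|}\|U(x)\|^2.\tag{9.1}$$
By Borel–Cantelli, for almost every $\theta$ this holds for all large $|m|$.

*Proof of Theorem 1.* By (9.1), every nonzero polynomially bounded solution with $E\in I$ satisfies $\limsup|m|^{-1}\log\|U(m)\|\le-L(E)$. Shnol's theorem then gives pure point spectrum in $I$. The matching lower bound on $\|U(m)\|$ follows from the upper bound on transfer matrices in (F1). Finally, exhaust $\mathcal O$ by countably many intervals. ∎

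*Proof of Theorem 2.* Apply (9.1) on $\bar I$ and sum over the eigenfunctions. Since $\sum_s\|U_s(x)\|^2\le2$ for each $x$, we get
$$\mathcal Q_\theta(m)\le C|m|e^{-L_I|m|+|m|^{1-c}}$$
outside a set of measure $e^{-|m|^c}$. This is the first claim, after decreasing $c$.

The dynamical bound follows because its integrand is at most $\min(1,\mathcal Q_\theta(m))$. Borel–Cantelli gives $\liminf(-|m|^{-1}\log\mathcal Q_\theta(m))\ge L_I$ for almost every $\theta$.

For the reverse inequality, note that the eigenvalues are dense in the spectrum in $I$. Keep one term of $\mathcal Q_\theta(m)$ with $L(E_s)$ arbitrarily close to $L_I$, and apply Theorem 1. ∎
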